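# No II₁ factor has a computable universal theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which tracial von Neumann algebras have a computable universal theory: they are the type I algebras with computable invariants. In every other algebra, one cannot even approximate the maximal trace of a quartic polynomial in 23 variables. We also show that II₁ factors have continuum many universal theories, answering a question of Goldbring.

## 1. Introduction

A *tracial algebra* is a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. Variables range over the unit ball, and sentences use the usual computable dense family of connectives. The universal theory $\mathrm{Th}_\forall(M)$ is *computable* if an algorithm approximates $\sigma^M$ to any given precision, for any given universal sentence $\sigma$.

### Previous results

Goldbring and Hart [GH1] proved that the Connes Embedding Problem has a positive answer if and only if every type II₁ algebra has a computable universal theory. The answer is negative by MIP\*=RE [J1], so *some* type II₁ algebra has an uncomputable universal theory. The strongest later results known to me are these.

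* The universal theory of the hyperfinite II₁ factor is uncomputable (Goldbring–Hart [GH2], using [J1]).
* The universal theory of a locally universal factor is uncomputable (Arulseelan–Manzoor [AM], using Lin's theorem MIPᶜᵒ=coRE [L]).
* II₁ factors have infinitely many universal theories [G, Corollary 3.12]. Goldbring asked whether they have continuum many [G, Question 3.13]. The continuum constructed in [GH1] uses non-factors.

The first two results concern the least and the greatest universal theory of a II₁ factor, and use sentences of unbounded size. In bounded size, Fu, Miller and Slofstra [FMS] proved undecidability of *exact* membership in sets of quantum correlations.

### New results

Write a type I tracial algebra as $\bigoplus_{d\ge1}M_d(\mathbb C)\otimes A_d$ with $A_d$ abelian. Let $t_d$ be the trace of the unit of the $d$-th summand. Let $a_{d,1}\ge a_{d,2}\ge\cdots$ be the traces of its minimal central projections, padded with zeros.

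**Theorem A.** *A tracial algebra has a computable universal theory if and only if it is of type I and the reals $t_d$, $a_{d,j}$ are uniformly computable. In particular, no type II₁ algebra has a computable universal theory.*

An oracle has *PA degree* if it computes a set separating the programs that output 1 from those that output 0. No such set is computable. For a \*-polynomial $f$, let $\mathrm{val}_M(f)=\sup_x\operatorname{Re}\tau(f(x))$.

**Theorem B.** *Suppose $M$ is not of type I. Every oracle that computes $\mathrm{val}_M$ on the \*-polynomials over $\mathbb Q(i)$ of degree at most 4 in 23 variables has PA degree. This is sharp: every oracle of PA degree computes the complete theory of some II₁ factor.*

**Theorem C.** *Let $T$ be a consistent computably enumerable (c.e.) extension of the theory of II₁ factors. There is a computable sequence $(\sigma_n)$ of universal sentences such that, for every $E\subseteq\mathbb N$, some separable $M_E\models T$ satisfies $\sigma_n^{M_E}=1_E(n)$ for all $n$. Hence $T$ has continuum many separable models, none of which embeds in an ultrapower of another.*

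These rest on an inseparability theorem. A *formula* will mean a nonempty list of Boolean clauses, each a disjunction of three literals, with repetitions allowed. An *assignment* in $M$ gives each variable $v$ an involution (a self-adjoint unitary) $u_v$. The bit $b$ corresponds to the eigenvalue $(-1)^b$. A clause with variables $v_1,v_2,v_3$ and falsifying values $c_1,c_2,c_3$ imposes the relations
$$[u_{v_i},u_{v_j}]=0,\qquad \prod_{i=1}^3\frac{1+(-1)^{c_i}u_{v_i}}2=0 .$$
The *defect* of an assignment is the largest 2-norm of a left-hand side. Let $\operatorname{gap}(\Phi)$ be the infimum of the defects in **all** tracial algebras. Call $\Phi$ *solvable* if it has an assignment of defect zero in a **matrix** algebra.

**Theorem D.** *From a program $e$ one can compute a formula $\Phi_e$ and a rational $\delta_e>0$ such that:*

* *if $e$ outputs 1, then $\Phi_e$ is solvable;*
* *if $e$ outputs 0, then $\operatorname{gap}(\Phi_e)\ge\delta_e$.*

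The statement MIP\*=RE gives soundness only against matrices. The statement MIPᶜᵒ=coRE does not provide matrix solutions. Theorem D has both properties for the same instances, so it applies to every algebra between the two extremes.

### Methods and credit

I expect that Theorem D could also be extracted from the compression theorem inside [L]. We give a direct proof that assumes neither MIP\*=RE nor MIPᶜᵒ=coRE. Its one deep input is the published tensor code theorem [J2]. The proof is short because it first repeats a game with independent questions exponentially often, and only then compresses.

Recursive compression and introspection come from [J1, NW]. We also use ideas from Gowers–Hatami stability [GoH], parallel repetition of free games [CS, JPY], rounding of almost synchronous strategies [V], the zero-on-a-subcube test [BS], and de la Salle's spectral gap argument [dlS]. The self-reference in Theorem C follows the classical construction of independent formulas [Mo].

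## 2. Preliminaries

We use two standard facts from logic. Tracial algebras and II₁ factors are computably axiomatizable [FHS, GH1]. For a c.e. theory $T$, the condition $\sup_{M\models T}\sigma^M<r$ is semidecidable in $\sigma$ and $r\in\mathbb Q$, and so is inconsistency of finite extensions of $T$ [BP].

Every separable tracial algebra embeds in a separable II₁ factor, so such factors suffice in the definition of the gap.

A *measurement* is a finite family $A=(A_a)$ of projections with sum 1. A measurement with outcomes in $\mathbb F_2^r$ is the same as a tuple of $r$ commuting involutions, its *bits*. For two measurements, the numbers $\tau(A_aB_b)$ form a probability distribution, their *joint law*. Put
$$\Delta(A,B)=\Pr[a\ne b]=\tfrac12\sum_a\|A_a-B_a\|_2^2 .$$
Then $\sqrt\Delta$ is a metric. Applying the same function to both outcomes does not increase $\Delta$. Also $\Delta$ is at most the sum of its values on corresponding bits, and on single bits it equals $\frac14\|u-v\|_2^2$.

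**Lemma 2.1.** *Let $u_1,\dots,u_n$ be involutions in a II₁ factor $M$ with $\|u_iu_j-c_{ij}u_ju_i\|_2\le\varepsilon$ for $i<j$, where $c_{ij}=\pm1$. Then some involutions $u_i'\in M$ satisfy these relations exactly, with $\|u_i-u_i'\|_2\le17n^2\varepsilon$.*

*Proof.* Let $\mathcal C$ be the twisted group algebra of $\mathbb F_2^n$ generated by involutions $\gamma_i$ with the exact relations. The ordered products $\gamma_S$, $S\subseteq[n]$, form an orthonormal basis of $H=L^2(\mathcal C)$. Work in $B(H)\otimes M$ with the trace $\mathrm{Tr}\otimes\tau$, and put $\eta=n^2\varepsilon$. The column
$$V=2^{-n/2}\sum_S|\gamma_S\rangle\otimes u_S^*$$
is an isometry. Reordering products gives $\|\gamma_SV-Vu_S\|_2\le\eta$ for every $S$.

Thus $D=\mathbb E_S\,\gamma_SVV^*\gamma_S^*$ commutes with $\mathcal C$ and is within $2\eta$ of $VV^*$. The relative commutant of $\mathcal C$ is diffuse. It therefore contains a projection $P$ of trace 1 occupying the top of the spectrum of $D$. This is a closest projection of trace 1 to $D$, so $\|P-VV^*\|_2\le4\eta$.

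Extend the polar part of $PV$ to an isometry $W$ with $WW^*=P$. Then $\|W-PV\|_2\le\|V-PV\|_2\le4\eta$. Take $u_i'=W^*\gamma_iW$. ∎

It is convenient to allow two more general kinds of *constraints* on involutions:

* **(B)** a given tuple commutes, and its joint spectrum is accepted by a given satisfiable Boolean circuit;
* **(D)** $(uv)^2=w$.

A constraint (B) holds *up to $\eta$* if the tuple is entrywise within $\eta$ in 2-norm of a tuple satisfying it. A constraint (D) holds up to $\eta$ if $\|(uv)^2-w\|_2\le\eta$.

**Lemma 2.2.** *A list of constraints of total size $S$ can be converted in polynomial time into a formula, with extra variables, such that:*

1. *if the list has a matrix solution, the formula is solvable;*
2. *an assignment of defect $\varepsilon$ in a II₁ factor satisfies each constraint up to $\mathrm{poly}(S)\varepsilon$.*

*Proof.* We remove (D) using the magic square. Introduce new variables and seven constraints of type (B), each on three commuting involutions:
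$$c=au,\quad f=vb,\quad g=av,\quad h=ub,\quad i=cf,\quad j=gh,\quad w=ij .$$
They imply $w=cfhg=a(uv)^2a=(uv)^2$, with constant loss in the approximate case.

Conversely, if $w=(uv)^2$ is an involution, it commutes with $u$ and $v$. Tensor with $M_2(\mathbb C)$. Where $w=1$, put $a=b=1$. Where $w=-1$, let $a,b$ be anticommuting Pauli matrices in the new factor. This solves the seven constraints.

For (B), introduce a variable for every wire and the usual clauses expressing an accepting computation. Add the clause $u\vee\neg u\vee v$ for every pair of wires, which forces commutation. Assertion 1 is clear. For assertion 2, make the wires commute by Lemma 2.1. By a union bound, the spectral projection on which some clause fails has trace at most $\mathrm{poly}(S)\varepsilon^2$. On that projection, replace the outcome by an accepted one. ∎

We use the following case of [J2, Theorem 1.2 and its formal version, Theorem 4.1]. The base code consists of the polynomials of degree at most 2 over $\mathbb F_{q^L}\cong\mathbb F_q^L$, evaluated on $\mathbb F_q$.

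**Theorem 2.3 (Ji–Natarajan–Vidick–Wright–Yuen).** *There are absolute constants $C,\gamma>0$ with the following property. Let $\mathbb F=\mathbb F_q$, $q\ge4$. In a separable tracial algebra $N$, suppose we have measurements*

* *$Y^p$ with outcomes in $\mathbb F^L$, for $p\in\mathbb F^m$;*
* *$Y^\ell$ with outcomes the polynomial maps $\ell\to\mathbb F^L$ of degree at most 2, for axis-parallel lines $\ell$;*
* *$Y^{p,p'}$ with outcomes in $\mathbb F^L\times\mathbb F^L$, for pairs of points.*

*Assume:*

1. *For each direction, $\mathbb E_p\,\Delta(Y^\ell(p),Y^p)\le\varepsilon$, where $\ell$ is the line through $p$ in that direction.*
2. *For each interval $I\subseteq[m]$ and uniformly random $p,p'$ agreeing outside $I$, the two marginals of $Y^{p,p'}$ have expected $\Delta$ at most $\varepsilon$ from $Y^p$ and $Y^{p'}$ respectively.*

*Then $N$ contains a measurement $G$, whose outcomes are $L$-tuples of polynomials of individual degree at most 2, with*
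$$\mathbb E_p\,\Delta(G(p),Y^p)\le Cm^C(\varepsilon^\gamma+q^{-\gamma}+e^{-\gamma m}).$$

## 3. Repeating a game with independent questions

Let $\Phi$ have clauses indexed by $\{0,1\}^s$. Two players receive independent uniform indices $x,y$ and answer $\alpha,\beta\in\{0,1\}^3$. They win if each answer satisfies its clause, and $\alpha_i=\beta_{i'}$ whenever position $i$ of $x$ and position $i'$ of $y$ carry the same variable.

Put $m=40s$ and $k=2^m$. A *strategy* for $k$ independent rounds consists of positive operator valued measures (POVMs) $P^{\mathbf x},Q^{\mathbf y}$ in a tracial algebra $N$. It answers $\mathbf a,\mathbf b$ with probability $\tau(P^{\mathbf x}_{\mathbf a}Q^{\mathbf y}_{\mathbf b})$.

**Lemma 3.1.** *For all sufficiently large $s$, if some strategy wins all $k$ rounds with probability at least $1/2$, then $\operatorname{gap}(\Phi)<2^{-s}$.*

*Proof.* **Choosing a round.** Let $w_J\ge1/2$ be the probability of winning all rounds in $J$. Choose $t$ uniformly in $\{0,\dots,\sqrt k-1\}$, then a uniform $t$-set $J$, then a uniform $j\notin J$. Telescoping gives
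$$\mathbb E\,(w_J-w_{J\cup\{j\}})\le k^{-1/2}.$$

For $\lambda=(\mathbf x_J,\mathbf a_J)$, define
$$A_\lambda^{x,\alpha}=\Pr[\mathbf x_J]\;\mathbb E\Big[\sum_{\mathbf a':\,\mathbf a'_J=\mathbf a_J,\ \mathbf a'_j=\alpha}P^{\mathbf x}_{\mathbf a'}\ \Big|\ \mathbf x_J,\ \mathbf x_j=x\Big].$$
Put $A^x_\lambda=\sum_\alpha A_\lambda^{x,\alpha}$ and $A_\lambda=\mathbb E_xA_\lambda^x$, so that $\sum_\lambda A^x_\lambda=1$. Let
$$H_A=\mathbb E_x\sum_\lambda\|(A_\lambda^x)^{1/2}-A_\lambda^{1/2}\|_2^2.$$
Define $B_\mu^{y,\beta},B_\mu^y,B_\mu,H_B$ in the same way for the second player.

We bound $H_A$ using relative entropy $D(\cdot\|\cdot)$. It is jointly convex, and $D(\rho\|\rho')\ge\|\rho^{1/2}-\rho'^{1/2}\|_2^2$ for densities [OP]. Fix $J$ and $\mathbf x_J$. The marginal of $P^{\mathbf x}$ on $\mathbf a_J$ is a density $\rho\le1$ in a direct sum of $8^t$ copies of $(N,\tau)$. It depends on the remaining questions. Let $\rho_{\le j}$ and $\rho_{<j}$ be its conditional expectations given the indicated questions. Joint convexity, independence and telescoping give
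$$\sum_{j\notin J}\mathbb E\,D\big(\mathbb E[\rho|\mathbf x_j]\,\big\|\,\mathbb E\rho\big)\le\sum_{j\notin J}\mathbb E\,D(\rho_{\le j}\|\rho_{<j})=\mathbb E\,D(\rho\|\mathbb E\rho)\le t\log8 .$$
The last inequality holds because $\rho\log\rho\le0$ and the identity has trace $8^t$. Thus $\mathbb EH_A$ and $\mathbb EH_B$ are $O(k^{-1/2})$. Fix $J,j$ with
$$w_J-w_{J\cup\{j\}}+H_A+H_B=O(k^{-1/2}).$$

**A strategy for one round.** Let $N'$ be the direct sum of copies of $N$ over the pairs $(\lambda,\mu)$ that win all rounds in $J$. Give it the sum trace $\mathrm{Tr}$. Choose POVMs $E^x,F^y$ in $N'$ such that, in each summand,
$$(A^x_\lambda)^{1/2}E^x_\alpha(A^x_\lambda)^{1/2}=A_\lambda^{x,\alpha},\qquad (B^y_\mu)^{1/2}F^y_\beta(B^y_\mu)^{1/2}=B_\mu^{y,\beta}.$$
Put
$$\xi_{xy}=\big((A_\lambda^x)^{1/2}(B_\mu^y)^{1/2}\big)_{\lambda,\mu},\qquad \xi=\big(A_\lambda^{1/2}B_\mu^{1/2}\big)_{\lambda,\mu}.$$
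Then $\|\xi\|_2^2=w_J\ge1/2$ and $\mathbb E\|\xi_{xy}-\xi\|_2^2\le2H_A+2H_B$.

The map $L_{xy}\zeta=\sum_{(\alpha,\beta)\text{ losing}}E^x_\alpha\zeta F^y_\beta$ is a positive contraction on $L^2(N')$, and
$$\mathbb E\langle L_{xy}\xi_{xy},\xi_{xy}\rangle=w_J-w_{J\cup\{j\}}.$$
Hence $\mathbb E\langle L_{xy}\xi,\xi\rangle=O(k^{-1/2})$. Normalize $\xi$. For **every** pair $x,y$ we get $\langle L_{xy}\xi,\xi\rangle\le\delta$, where $\delta=O(4^sk^{-1/2})=O(2^{-18s})$.

By Naimark dilation in $M_8(N')$, with $\xi$ placed in the top left corner, we may assume that $E^x,F^y$ are projective. Merge the falsifying outcome of $E^x$ into another outcome; this increases no losing probability.

**Passing to a trace.** Let $u_{x,i}$ and $v_{y,i}$ be the bits of $E^x$ and $F^y$. The triple $(u_{x,i})_i$ satisfies clause $x$ exactly. If $(x,i)$ and $(y,i')$ carry the same variable, then
$$\|u_{x,i}\xi-\xi v_{y,i'}\|_2^2\le4\delta,\qquad\text{hence}\qquad\|(u_{x,i}-u_{y,i'})\xi\|_2^2\le16\delta .$$
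With $\rho=\xi\xi^*$, the first estimate gives $\|u_{x,i}\rho u_{x,i}-\rho\|_1=O(\delta^{1/2})$.

Let $p_t=1_{(t,\infty)}(\rho)$, so that $\int_0^\infty p_t\,dt=\rho$. The Powers–Størmer inequality and Connes' lemma [Co, §1.2] give, for densities $\rho,\rho'$,
$$\int_0^\infty\|1_{(t,\infty)}(\rho)-1_{(t,\infty)}(\rho')\|_2^2\,dt\le2\|\rho-\rho'\|_1^{1/2}.$$
Summing over positions, and over pairs of positions carrying the same variable, yields
$$\int_0^\infty\Big(\sum\|[u_{x,i},p_t]\|_2^2+\sum\|(u_{x,i}-u_{y,i'})p_t\|_2^2\Big)dt=O(4^s\delta^{1/4}).$$
So for some nonzero $p=p_t$, the integrand is $O(4^s\delta^{1/4})\,\mathrm{Tr}(p)$.

Assign to each variable the sign of $pu_{x,i}p$, for one of its occurrences. In the corner cut by $p$, with normalized trace, this assignment has defect $O(2^s\delta^{1/8})=O(2^{-5s/4})$. ∎

## 4. Compression

An *$s$-description* of $\Phi$ is a circuit of size at most $s^2$ that maps $x\in\{0,1\}^s$ to the clause with index $x$.

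**Proposition 4.1.** *There are constants $c,s_0$ and a polynomial-time algorithm that converts an $s$-description of $\Phi$ into an explicitly listed formula $\Psi$ such that, for $s\ge s_0$:*

1. *if $\Phi$ is solvable, so is $\Psi$;*
2. *if $\operatorname{gap}(\Phi)\ge2^{-s}$, then $\operatorname{gap}(\Psi)\ge s^{-c}$.*

### 4.1 Encoding the rounds

Keep $m=40s$. Let $h\ge s$ be the least number of the form $2\cdot3^i$. Let $\mathbb F=\mathbb F_2[t]/(t^h+t^{h/2}+1)$, a field with $q=2^h$ elements. Index the rounds by $\{0,1\}^m\subset\mathbb F^m$.

A *table* $w:\{0,1\}^m\to\mathbb F_2^r$ has the multilinear extension
$$\hat w(p)=\sum_j\chi_j(p)w(j),\qquad \chi_j(p)=\prod_{i=1}^m(1+j_i+p_i).$$
For $l\le hr$, the $l$-th bit of $\hat w(p)$ has the form $c_l(p)\cdot w$, where $c_l(p)$ is a table and the dot product is over $\mathbb F_2$. We need two facts.

First, if $w\ne0$, then $\Pr_p[\hat w(p)\neq0]\ge1-m/q\ge1/2$ for large $s$. Decomposing into characters, we get for every unitary representation $\pi$ of the group of tables and every vector $\zeta$,
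$$\mathbb E_\alpha\|\pi(\alpha)\zeta-\zeta\|^2\le\sum_l\mathbb E_p\|\pi(c_l(p))\zeta-\zeta\|^2. \tag{1}$$

Second, $c_l(p)\cdot c_{l'}(p')$ is computable in polynomial time. It is zero if $l,l'$ belong to different components of $\mathbb F^r$. Otherwise, write each of the two coordinate functionals as $z\mapsto\sum_{a<h}(\theta z)^{2^a}$, expand, and use
$$\sum_j\chi_j(p)^{2^a}\chi_j(p')^{2^b}=\prod_{i=1}^m\big(1+p_i^{2^a}+(p_i')^{2^b}\big).$$

The winning condition of §3 can be written as $f(x,y,a)=g(x,y,b)$, with values in $\mathbb F_2^{11}$. For each pair $(i,i')$, the two sides record $a_i$ and $b_{i'}$ if those positions carry the same variable, and 0 otherwise. The last two bits are $(1_{a\text{ falsifies }x},0)$ for $f$ and $(0,1_{b\text{ falsifies }y})$ for $g$.

Write $z=(x,y)$. Let $K_A$ and $K_B$ be NAND circuits of size $\mathrm{poly}(s)$ computing $f(z,a)$ and $g(z,b)$. Let $K_X$ have input $z$ and no gates.

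Let $Y\in\{A,B,X\}$. A *$Y$-certificate* is a tuple of $m$-variate polynomials of individual degree at most 2. It contains polynomials $w,w'$ for every wire of $K_Y$, and further polynomials $h_{Q,i}$, subject to the identities
$$w'=w^2,\qquad Q=\sum_{i=1}^mp_i(p_i+1)h_{Q,i}. \tag{2}$$
Here $Q$ runs over $w^2+w$ for all wires and $w_3+1+w_1w_2$ for all gates. The tuple has length $L_Y=\mathrm{poly}(s)$.

The first identity forces $w$ to be multilinear. The others then say that the wire polynomials extend Boolean tables which form a correct computation in every round. Conversely, every input table has a certificate: divide $Q$ successively by the $p_i(p_i+1)$, and note that the multilinear remainder vanishes on the cube. By the Schwartz–Zippel lemma, a tuple of individual degree at most 2 that is not a certificate satisfies (2) at a fraction at most $4m/q$ of the points.

### 4.2 The formula Ψ

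Apply Lemma 2.2 to the following list. Bold letters denote tuples of involutions, and $Y$ ranges over $A,B,X$.

**(C1)** The Pauli relations on $2mh$ qubits. The diagonal generators form two $\mathbb F^m$-valued measurements $\mathbf p,\mathbf p'$. Call the other generators their *flips*.

**(C2)** A tuple $\mathbf Y$ encodes an element of $\mathbb F^{L_Y}$. The tuple $(\mathbf p,\mathbf p',\mathbf Y)$ commutes, and $\mathbf Y$ satisfies (2) at the point $\mathbf p$. Also $\mathbf Y$ commutes with the flips of $\mathbf p'$.

**(C3)** For $i\le m$, a tuple $\mathbf Y_i$ encodes a polynomial $\mathbb F\to\mathbb F^{L_Y}$ of degree at most 2. The tuple $(\mathbf p,\mathbf p',\mathbf Y,\mathbf Y_i)$ commutes, and $\mathbf Y_i(\mathbf p_i)=\mathbf Y$. Also $\mathbf Y_i$ commutes with the flips of $\mathbf p'$ and of $\mathbf p_i$.

**(C4)** For each interval $I\subseteq[m]$, let $p'_I$ be $p'$ with the coordinates outside $I$ set to zero. Let $S_I$ be the involution $|p,p'\rangle\mapsto|p+p'_I,p'\rangle$. Require that $\mathbf Y^I=S_I\mathbf YS_I$ and that $(\mathbf Y,\mathbf Y^I)$ commutes.

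These are allowed constraints. The involution $S_I$ is a Boolean function of $\mathbf p'$ and the flips of $\mathbf p$, which commute. A relation $u'=S_IuS_I$ between commuting $u,u'$ is expressed by $w=u'u$ and $(S_Iu)^2=w$.

**(C5)** The bits of the $(z,f)$-wires of $\mathbf A$ equal those of the $(z,g)$-wires of $\mathbf B$.

**(C6)** If $u$ is bit $l$ of the $z$-wires of $\mathbf A$, and $v$ is bit $l'$ of the $z$-wires of $\mathbf X^{[m]}$, then
$$(uv)^2=(-1)^{c_l(\mathbf p)\cdot c_{l'}(\mathbf p+\mathbf p')}.$$
The right side is a new variable, defined by a constraint (B). In addition, the $a$-wires of $\mathbf A$ commute with the $y$-wires of $\mathbf X^{[m]}$, and the $b$-wires of $\mathbf B$ commute with its $x$-wires.

The list can be written down in time $\mathrm{poly}(s)$.

### 4.3 Proof of Proposition 4.1(1)

From now on in this section, $x,y,z,a,b$ denote tables. Take a solution of $\Phi$ in $M_d(\mathbb C)$, and let $E^{x_j}$ be the joint measurement of the variables of clause $x_j$. On $\ell^2(\{z\})\otimes(\mathbb C^d)^{\otimes k}$, put
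$$A_{z,a}=|z\rangle\langle z|\otimes\bigotimes_jE^{x_j}_{a_j},\qquad B_{z,b}=|z\rangle\langle z|\otimes\bigotimes_jE^{y_j}_{b_j}.$$
Let $X$ be the measurement for which $\sum_z(-1)^{\beta\cdot z}X_z$ is translation by $\beta$ on the first factor.

Fix a certificate for every outcome. Let $Y^p$ and $Y^\ell$ report its value at $p$ and its restriction to $\ell$. Tensor with $B(\ell^2(\mathbb F^m\times\mathbb F^m))$. Let $\mathbf Y$ and $\mathbf Y_i$ be diagonal, with fibres $Y^p$ and $Y^\ell$ over $(p,p')$, where $\ell$ is the line through $p$ in direction $i$.

Then (C1)–(C4) hold, since all $Y^p,Y^\ell$ are functions of the single measurement $Y$. Constraint (C5) holds because both players use the same exact solution. Constraint (C6) holds by the Weyl relations, and because the first player's answer does not depend on $y$, nor the second player's on $x$.

### 4.4 Proof of Proposition 4.1(2)

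Suppose no constants $c,s_0$ work. Then there is a sequence of instances, with $s\to\infty$ and $\operatorname{gap}(\Phi)\ge2^{-s}$, for which $\Psi$ has an assignment of *negligible* defect in a separable II₁ factor $M$. Negligible means $O(s^{-C})$ along the sequence, for every $C$. This property survives multiplication by $\mathrm{poly}(s)$ and taking fixed positive powers. We write $\approx0$ for it.

**Step 1: local measurements.** By Lemmas 2.2 and 2.1, we may assume that (C1) holds exactly. Then $M=B(\ell^2(\mathbb F^m\times\mathbb F^m))\otimes N$ for a II₁ factor $N$.

Conjugations by the Pauli generators commute with each other. So each bit of $\mathbf Y$ or $\mathbf Y_i$ is negligibly far from its conditional expectation onto the commutant of the generators listed for it in (C2) or (C3). Replace the bit by the sign of that expectation. The resulting operators are diagonal, with fibres depending only on $p$, respectively on the line $\ell$. Apply Lemma 2.1 in each fibre. This gives measurements $Y^p,Y^\ell$ in $N$, at negligible cost in mean square.

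All constraints still hold up to negligible error. Compare with the exact tuples in the constraints (B), using the properties of $\Delta$. We find:

* $Y^p$ violates (2) with negligible average probability;
* hypothesis 1 of Theorem 2.3 holds with negligible error;
* $S_I$ is negligibly far from the intended permutation, so $\mathbf Y^I$ is negligibly far from the tuple with fibres $Y^{p+p'_I}$.

By (C4), the bits of $Y^p$ and $Y^{p+p'_I}$ commute up to negligible mean square error. Apply Lemma 2.1 to the bits of each unordered pair of point measurements. This gives pair measurements satisfying hypothesis 2 with negligible error.

**Step 2: global measurements.** Theorem 2.3 gives, for each $Y$, a polynomial-valued measurement $G$ with $\mathbb E_p\Delta(G(p),Y^p)\approx0$. Its outcome is a certificate outside a projection of negligible trace. On that projection, change the outcome to a fixed certificate.

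Reading off the input tables gives measurements $(A_{z,a})$, $(B_{z,b})$ and $(X_z)$ in $N$. Distinct tables have extensions that differ at half the points or more. So (C5) implies that, under the joint law $\tau(A_{z,a}B_{z',b})$,
$$\Pr\big[(z,f(z,a))\ne(z',g(z',b))\big]\approx0. \tag{3}$$

Let $Z_z=\sum_aA_{z,a}$, $A_a=\sum_zA_{z,a}$ and $B_b=\sum_zB_{z,b}$. Write $Z(\alpha)=\sum_z(-1)^{\alpha\cdot z}Z_z$, and define $X(\beta)$ likewise. The points $p$ and $p+p'$ are independent. So (C6) shows that
$$\|Z(\alpha)X(\beta)-(-1)^{\alpha\cdot\beta}X(\beta)Z(\alpha)\|_2^2$$
has negligible mean when $\alpha=c_l(p)$ and $\beta=c_{l'}(p'')$ for independent uniform $p,p''$.

Apply (1) to the representation $\alpha\mapsto(-1)^{\alpha\cdot\beta}\operatorname{Ad}Z(\alpha)$ on $L^2(N)$ and the vector $X(\beta)$. Then apply it again with the roles reversed. This shows that the mean over *uniform* tables $\alpha,\beta$ is negligible. The same argument applies to the commutation relations in (C6).

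Write $\beta=(\beta_1,\beta_2)$, $U=X(\beta_1,0)$ and $V=X(0,\beta_2)$. Parseval's identity in $\alpha$ gives
$$\mathbb E_\beta\Big(\sum_z\|UVZ_zUV-Z_{z+\beta}\|_2^2+\sum_a\|[A_a,V]\|_2^2+\sum_b\|[B_b,U]\|_2^2\Big)\approx0. \tag{4}$$

**Step 3: a strategy.** Define POVMs by
$$P^x_a=\sum_{z=(x_0,y_0)}Z_z\,X(x+x_0,0)\,A_a\,X(x+x_0,0)\,Z_z,$$
$$Q^y_b=\sum_{z=(x_0,y_0)}Z_z\,X(0,y+y_0)\,B_b\,X(0,y+y_0)\,Z_z.$$
Their probability of losing some round is
$$\mathbb E_\beta\sum_{z,a,b:\ f(z+\beta,a)\ne g(z+\beta,b)}\|A_aUZ_zVB_b\|_2^2 .$$
Multiply each operator by $V$ on the left and $U$ on the right. Move $V$ past $A_a$, move $U$ past $B_b$, and replace $UVZ_zUV$ by $Z_{z+\beta}$. The squared errors of these three steps, summed over $z,a,b$, are the three terms of (4). This uses $\sum_i\|E_i\zeta\|_2^2=\sum_i\|\zeta E_i\|_2^2=\|\zeta\|_2^2$ for a measurement $E$.

Up to negligible error, the losing probability is therefore
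$$\sum_{f(z,a)\ne g(z,b)}\|A_aZ_zB_b\|_2^2=\sum_{f(z,a)\neq g(z,b)}\ \sum_{z'}\tau(A_{z,a}B_{z',b}).$$
This is negligible by (3). Lemma 3.1 gives $\operatorname{gap}(\Phi)<2^{-s}$ for large $s$, a contradiction. ∎

## 5. Proof of Theorem D

**Lemma 5.1.** *There is a constant $C$ with the following property. Given $n$ and a program $\pi$ of length at most $n$, one can compute in time $\mathrm{poly}(n)$ an $s$-description of a formula $\Phi$, with $(C+2)n\le s\le\mathrm{poly}(n)$. If $\pi$ prints a formula $\Psi$ within $2^n$ steps, then*
$$\Psi\text{ solvable}\ \Rightarrow\ \Phi\text{ solvable},\qquad\operatorname{gap}(\Phi)\ge2^{-Cn}\operatorname{gap}(\Psi).$$

*Proof.* A fixed machine runs $\pi$ for $2^n$ steps and renames the printed variables as $n$-bit strings. For every possible clause $R$ on these variables, it writes in a predetermined cell a bit $b_R$ saying whether $R$ occurs. This takes $2^{O(n)}$ steps.

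The Cook–Levin formula of this computation has size $2^{O(n)}$ and a unique Boolean solution. Its clauses are computable from their indices in time $\mathrm{poly}(n)$. Add clauses forcing all its variables to commute. For each possible clause $R=\ell_1\vee\ell_2\vee\ell_3$, add variables $w_{R,i}$, clauses expressing $w_{R,i}=\neg b_R\vee\ell_i$, and the clause $w_{R,1}\vee w_{R,2}\vee w_{R,3}$. This is $\Phi$. Padding gives an $s$-description with $s$ as required.

A solution of $\Psi$ extends to $\Phi$ by giving the Cook–Levin variables their scalar values.

Conversely, take an assignment for $\Phi$ of defect $\varepsilon$. By Lemma 2.1 and a union bound, each $b_R$ is within $2^{O(n)}\varepsilon$ of its scalar value. If $R$ occurs in $\Psi$, each $w_{R,i}$ is then within $2^{O(n)}\varepsilon$ of $\ell_i$. So the induced assignment for $\Psi$ has defect $2^{O(n)}\varepsilon$. ∎

By Kleene's recursion theorem, there is a program that on input $(e,n)$ prints a formula $\Psi_{e,n}$ as follows. It first runs $e$ for $n$ steps.

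* If $e$ has output 1, it prints $v\vee v\vee v$.
* If $e$ has output 0, it prints $(v\vee v\vee v)\wedge(\neg v\vee\neg v\vee\neg v)$, whose gap is at least $1/2$.
* Otherwise it forms the code $\pi$ of the program "print $\Psi_{e,n+1}$". It applies Lemma 5.1 to $(n,\pi)$, then Proposition 4.1, and prints the result. If $|\pi|>n$, it prints any fixed formula.

The code $\pi$ has length $O(|e|+\log n)$ and is never executed. So the running time is $\mathrm{poly}(|e|+n)$. We can therefore compute $n_e\geq1$ such that, for all $n\ge n_e$, we have $|\pi|\le n$, the program $\pi$ halts within $2^n$ steps, $s\ge s_0$, and $s^{-c}\ge2^{-n}$.

In the third case, for $n\ge n_e$, solvability of $\Psi_{e,n+1}$ implies solvability of $\Psi_{e,n}$. Moreover,
$$\operatorname{gap}(\Psi_{e,n+1})\ge2^{-n-1}\ \Rightarrow\ \operatorname{gap}(\Phi)\ge2^{-s}\ \Rightarrow\ \operatorname{gap}(\Psi_{e,n})\ge2^{-n}.$$
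Downward induction from the halting time of $e$ proves Theorem D, with $\Phi_e=\Psi_{e,n_e}$ and $\delta_e=2^{-n_e}$. ∎

## 6. Proof of Theorem B

We encode a whole formula in the coefficients of one quartic polynomial.

**Proposition 6.1.** *Given a formula $\Phi$ and rationals $\delta,\varepsilon>0$, one can compute a \*-polynomial $f$ of degree at most 4 in 23 variables, with computable coefficients, such that for every tracial algebra $M$:*

1. *if $\Phi$ is solvable, then $\mathrm{val}_M(f)$ is at least the trace of the unit of the type II₁ summand of $M$;*
2. *if $\operatorname{gap}(\Phi)\ge\delta$, then $\mathrm{val}_M(f)\le\varepsilon$.*

*Proof.* Repeat clauses so that the numbers $n_1$ of variables and $n_2$ of clauses are coprime. Put $n=n_1n_2$ and $\omega_j=e^{2\pi i/n_j}$.

For $r\in\{1,2,3\}$ and $t\ge0$, let $\beta_r^+(t)=1$ if the $r$-th literal of clause $t\bmod n_2$ is the variable $t\bmod n_1$. Let $\beta_r^-(t)=1$ if it is the negation of that variable. Otherwise these bits are 0. Put
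$$\theta_r^\pm=\sum_{t\ge0}4^{-t-1}\beta_r^\pm(t).$$

The 23 variables are $z,p,v,w_1,\dots,w_4,V,U,U_1,U_2$, six variables $b_r^\pm$ and six variables $y_r^\pm$. Consider the following relations, all of degree at most 2.

* $z$ is a projection acting as a unit for all variables. The elements $V,U,U_1,U_2$ are unitaries of $zMz$, and $p,v,w_r,b_r^\pm$ are projections.
* $U=U_1U_2=U_2U_1$, $\ VU_j=\omega_jU_jV$, and $Vp=p$.
* $v,w_r,b_r^\pm$ commute with $V$. The element $v$ commutes with $U_2$. The $w_r$ commute with $U_1$ and with each other.
* $w_4=w_1w_2$ and $w_4w_3=0$.
* $b_r^+(v+w_r-z)=0$ and $b_r^-(v-w_r)=0$.
* $U(4y_r^\pm-b_r^\pm)=y_r^\pm U$ and $y_r^\pm p=\theta_r^\pm p$.

Write these relations as $R=0$ for $R\in\mathcal R$, and put
$$f_{K,L}=z-K(z-np)-L\sum_{R\in\mathcal R}R^*R .$$

**Assertion 1 holds for all $K,L$.** Take a solution of $\Phi$ in $M_d(\mathbb C)$ and work on $\mathbb C^{n_1}\otimes\mathbb C^{n_2}\otimes\mathbb C^d$. Let $z=1$ and let $U_1,U_2$ be the cyclic shifts. The following operators are block diagonal, and over $(i,j)$:

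* $V$ is $\omega_1^i\omega_2^j$, and $p$ is the indicator of $(i,j)=(0,0)$;
* $v$ is the projection "variable $i$ is true";
* $w_r$, for $r\le3$, is the projection "literal $r$ of clause $j$ is false";
* $b_r^\pm$ is $\beta_r^\pm(t)$, where $t\equiv i\pmod{n_1}$ and $t\equiv j\pmod{n_2}$.

Put $U=U_1U_2$, $w_4=w_1w_2$ and
$$y_r^\pm=\sum_{t\ge0}4^{-t-1}U^{-t}b_r^\pm U^t. \tag{5}$$
All relations hold, and $n\tau(p)=\tau(z)$. Embed this matrix algebra unitally in the type II₁ summand of $M$. Then $\tau(f_{K,L})=\tau(z)$, as required.

**Exact solutions.** In any exact solution, $U^tpU^{-t}$ lies under the $(\omega_1\omega_2)^t$-eigenprojection of $V$. These eigenvalues are distinct for $0\le t<n$, so $\tau(z-np)\ge0$.

Suppose equality holds and $z\neq0$. Then $p$ is the whole 1-eigenprojection of $V$. For integers $i,j$, the map
$$x\mapsto x(i,j)=pU_1^{-i}U_2^{-j}\,x\,U_1^iU_2^jp$$
is therefore a \*-homomorphism on the commutant of $V$ in $zMz$. Changing $i$ by $n_1$, or $j$ by $n_2$, conjugates it by a unitary of $pMp$.

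The last relations imply (5), and hence
$$\sum_{t\ge0}4^{-t-1}\big(b_r^\pm(t,t)-\beta_r^\pm(t)p\big)=0 .$$
Each bracket has operator norm 0 or 1. A first nonzero term could not be cancelled by the later ones, so all brackets vanish. Thus every $b_r^\pm(i,j)$ is the intended scalar.

Also $v(i,j)=v(i,0)$ and $w_r(i,j)=w_r(0,j)$. The remaining relations now say that the projections $v(i,0)$, $0\le i<n_1$, solve $\Phi$ exactly in $pMp$.

**Choosing $K$ and $L$.** For an arbitrary tuple of contractions, regard $v(i,0)$ as a \*-polynomial. Let $D$ be the largest 2-norm error in the relations saying that $p$ is a projection and that the $v(i,0)$ are subprojections solving $\Phi$ with unit $p$.

Rounding to projections by functional calculus changes these errors by $O(D)$. Normalizing the trace of a corner divides them by the square root of its trace. So we can compute a rational $\eta>0$ such that
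$$D<\eta\quad\text{and}\quad\operatorname{Re}\tau(p)>\varepsilon/(2n) \tag{6}$$
together imply $\operatorname{gap}(\Phi)<\delta$. Call a tuple *bad* if (6) fails. Ultraproducts of bad tuples are bad.

There is an integer $K\ge1$ such that every bad exact solution has $\tau(z)-K\tau(z-np)<\varepsilon$. Otherwise an ultraproduct over $K$ would be a bad exact solution with $\tau(z)\ge\varepsilon$ and $\tau(z-np)=0$. We have just shown that such a solution satisfies (6).

For this $K$, there is an integer $L\ge1$ such that every bad tuple has $\operatorname{Re}\tau(f_{K,L})<\varepsilon$. Otherwise an ultraproduct over $L$ would contradict the choice of $K$.

Suprema over all tracial algebras are attained in ultraproducts. So this property of $(K,L)$ says exactly that
$$\sup_x\ \min\Big(\operatorname{Re}\tau(f_{K,L})-\varepsilon,\ \max\big(D-\eta,\ \tfrac{\varepsilon}{2n}-\operatorname{Re}\tau(p)\big)\Big)$$
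has negative supremum over all tracial algebras. That is semidecidable, after effectively approximating the coefficients. A search therefore finds a suitable pair; put $f=f_{K,L}$.

If $\operatorname{gap}(\Phi)\ge\delta$, every tuple is bad, and assertion 2 follows. ∎

Now suppose $M$ is not of type I. Fix a rational $\varepsilon>0$ such that the unit of its type II₁ summand has trace at least $2\varepsilon$. Apply Proposition 6.1 to $(\Phi_e,\delta_e,\varepsilon)$, obtaining $f_e$. Then $\mathrm{val}_M(f_e)\ge2\varepsilon$ if $e$ outputs 1, and $\mathrm{val}_M(f_e)\le\varepsilon$ if $e$ outputs 0.

The function $\mathrm{val}_M$ is 1-Lipschitz for the $\ell^1$-norm on coefficients, so we may approximate $f_e$ over $\mathbb Q(i)$. An oracle for $\mathrm{val}_M$ thus separates the two sets of programs and has PA degree.

Conversely, the complete theories of II₁ factors form a nonempty effectively closed subset of a computable product of compact intervals. Every oracle of PA degree computes a point of such a set, since it computes a path through every infinite computable binary tree. ∎

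## 7. Proof of Theorem A

By Theorem B, we may assume that $M$ is of type I.

**The invariants compute the theory.** A universal sentence is the maximum of a computable continuous function on a compact set
$$K(M)=\overline{\{(\operatorname{Re}\tau(f_i(x)))_{i\le r}:\ x\text{ a tuple of contractions}\}}\subseteq\mathbb R^r .$$
The sets $K_d=K(M_d(\mathbb C))$ are uniformly computable in the Hausdorff metric and have a common computable bound. Approximation by simple functions gives
$$K(M)=\sum_d\Big(\sum_ja_{d,j}K_d+\Big(t_d-\sum_ja_{d,j}\Big)\operatorname{conv}K_d\Big).$$

Since $\sum_dt_d=1$, we can effectively discard a tail in $d$. Since $a_{d,j}\le1/j$, the Shapley–Folkman lemma shows that convexifying all terms with $j>J$ changes the sum by $O(1/J)$, with a computable constant. The resulting set depends only on finitely many $t_d$ and $a_{d,j}$. So $\mathrm{Th}_\forall(M)$ is computable from the invariants, uniformly.

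**The theory computes $(t_d)$.** The standard polynomial $S_{2n}$ vanishes on $M_d(\mathbb C)$ for $d\le n$, by the Amitsur–Levitzki theorem. On the other hand,
$$S_{2n}(e_{12},e_{22},e_{23},e_{33},\dots,e_{n,n+1},e_{n+1,n+1})=e_{1,n+1}.$$
So for $d>n$, one of its values on contractions is a partial isometry of rank $\lfloor d/(n+1)\rfloor\ge d/(2n+2)$. Hence the polynomial $F=\sum_{i=1}^{2n+2}y_iS_{2n}(x)y_i'$ takes the value 1 on contractions in $M_d(\mathbb C)$ for every $d>n$. It follows that
$$\inf\|1-F\|_2^2=t_1+\dots+t_n .$$

**The theory computes $(a_{d,j})$.** Assume $\mathrm{Th}_\forall(M)$ is computable, so that $(t_d)$ is computable. Consider the nonnegative arrays $a'$ that are nonincreasing in $j$ and satisfy $\sum_ja'_{d,j}\le t_d$. They form an effectively closed subset of the Hilbert cube. By the first part, so do those arrays whose algebra has the same universal theory as $M$. An effectively closed singleton in the Hilbert cube is computable, so it remains to prove uniqueness.

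Suppose the separable algebras with invariants $(t,a)$ and $(t,a')$ have the same universal theory. Then the first embeds in an ultrapower of the second, and that ultrapower again has invariants $(t,a')$.

The summands with $d>n$ have no nonzero normal homomorphism into those with $d\le n$. Comparing traces, the embedding maps each $d$-th summand unitally into the $d$-th summand. The image of its centre commutes with a unital copy of $M_d(\mathbb C)$, so it is central.

Every atom of the larger centre lies under an atom of the smaller one. Hence $\sum_{j\le J}a'_{d,j}\le\sum_{j\le J}a_{d,j}$ for all $d,J$. By symmetry, $a=a'$. ∎

## 8. Proof of Theorem C

For a tuple $x$ of contractions, let $D_e(x)$ be the largest 2-norm error in the relations of $\Phi_e$ and the relations $x_v=x_v^*$, $x_v^2=1$. Rounding to involutions gives $\operatorname{gap}(\Phi_e)\le CD_e(x)$ for an absolute integer $C$. Put
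$$\psi_e=\sup_x\ \max\big(0,\ 1-C\delta_e^{-1}D_e(x)\big).$$
By Theorem D, if $e$ outputs $b\in\{0,1\}$, then $\psi_e^M=b$ in every II₁ factor $M$.

By the recursion theorem, there is a computable sequence of programs $e(n)$ that all run the same search. They look for a finite binary string $w$ such that
$$T\cup\{\psi_{e(i)}=w_i:\ i<|w|\}$$
is inconsistent. If $w$ is the first string found and $n<|w|$, then $e(n)$ outputs $w_n$.

If the search succeeded, every model of $T$ would satisfy the displayed conditions. This contradicts the consistency of $T$. So all these extensions are consistent.

Put $\sigma_n=\psi_{e(n)}$. Compactness and the Löwenheim–Skolem theorem give the models $M_E$. If $M_E$ embeds in an ultrapower of $M_{E'}$, then $\sigma_n^{M_E}\le\sigma_n^{M_{E'}}$ for all $n$, so $E\subseteq E'$. An antichain of size continuum in $\mathcal P(\mathbb N)$ gives the last assertion. ∎
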